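\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}

\newcommand{\trace}{\mathrm{trace}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tM}{\widetilde{M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{con}{Convention}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[The converse of the Kai-Ohsawa theorem]{Proof of the converse of the Kai-Ohsawa theorem for closed K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the universal cover of a closed K\"ahler manifold has a K\"ahler potential with gradient of constant length if and only if it is a bounded symmetric domain with an invariant metric. Nothing is assumed about the curvature. As an application, we determine the case of equality in Gromov's lower bound for the spectrum of a K\"ahler hyperbolic manifold.
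\end{abstract}

\maketitle

\section{Introduction}
\subsection{Definitions and main result.}
Throughout, $(M,g,J)$ is a closed, connected K\"ahler manifold of real dimension $2n\ge 2$, with smooth positive definite metric $g$ and K\"ahler form $\omega=g(J\cdot,\cdot)$. We write $\tM$ for its universal cover and $\Gamma$ for the group of deck transformations. The lifts of $g,J,\omega$ to $\tM$ keep their names.

\begin{defn}
A smooth function $\varphi:\tM\to\mathbb{R}$ is a \emph{potential} if $i\partial\bar\partial\varphi=\omega$. It has \emph{constant gradient length} if the function $|\grad\,\varphi|$ is constant.
\end{defn}

\begin{exmp}
\label{ex:ball}
Let $b$ be a Busemann function on the complex hyperbolic space of holomorphic sectional curvature $-4\kappa^2$, $\kappa>0$. Its Hessian has the eigenvalue $0$ on $\grad\,b$, the eigenvalue $2\kappa$ on $J\grad\,b$, and the eigenvalue $\kappa$ on their orthogonal complement. Hence $b/\kappa$ is a potential, and its gradient has length $1/\kappa$.
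\end{exmp}

\begin{exmp}
\label{ex:KO}
On the Siegel upper half space, $\varphi(Z)=-\log\det\mathrm{Im}\,Z$ is a potential of an invariant metric. The maps $Z\mapsto aZa^{T}+b$ act transitively and change $\varphi$ only by constants, so $\varphi$ has constant gradient length. More generally, Kai and Ohsawa \cite{KO} proved that the Bergman metric of every bounded homogeneous domain has a potential of constant gradient length.

The existence of such a potential is preserved under rescaling and under products. Therefore every invariant K\"ahler metric on a bounded symmetric domain has one.
\end{exmp}

Our main result says that no other example covers a closed manifold.

\begin{thm}
\label{thm:main}
Let $(M,g,J)$ be a closed, connected K\"ahler manifold. Then $\tM$ admits a potential of constant gradient length if and only if $(\tM,g,J)$ is a Hermitian symmetric space of noncompact type.
\end{thm}

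A complete K\"ahler-Einstein metric of negative scalar curvature is invariant under all biholomorphisms \cite{Yau}, and so is the Bergman metric. This gives

\begin{cor}
\label{cor:KE}
Let $X$ be a simply connected complex manifold covering a closed complex manifold. Suppose that $X$ carries a complete K\"ahler-Einstein metric of negative scalar curvature, or that it is a bounded domain with its Bergman metric. This metric has a potential of constant gradient length if and only if $X$ is biholomorphic to a bounded symmetric domain.
\end{cor}

\begin{rem}
The closed quotient cannot be replaced by completeness, or even by homogeneity: the theorem of Kai and Ohsawa applies to the non-symmetric homogeneous domains. Nor can ``constant'' be replaced by ``almost constant'', since one may add a small $\Gamma$-invariant function to the potential of a symmetric metric.
\end{rem}

Following Gromov \cite{Gromov}, $M$ is called \emph{K\"ahler hyperbolic} if $\omega=d\eta$ on $\tM$ for a bounded $1$-form $\eta$. The bottom of the spectrum
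$$\lambda_0(\tM)=\inf\Big\{\int_{\tM}|du|^2:\ u\in C^\infty_c(\tM),\ \int_{\tM}u^2=1\Big\}$$
is then bounded from below in terms of $\|\eta\|_\infty$. Theorem \ref{thm:main} allows us to find the manifolds for which the bound is attained.

\begin{thm}
\label{thm:spec}
Let $(M,g,J)$ be a closed, connected K\"ahler manifold of real dimension $2n$. Let $\eta$ be a bounded measurable $1$-form on $\tM$ with $d\eta=\omega$ in the sense of distributions. Then
\begin{equation}
\label{eq:gromov}
\lambda_0(\tM)\ \ge\ \frac{n^2}{4\|\eta\|_\infty^2}.
\end{equation}
Equality holds for some $\eta$ if and only if $\tM$ is a product $\mathbb{C}H^{n_1}\times\dots\times\mathbb{C}H^{n_k}$ of complex hyperbolic spaces whose holomorphic sectional curvatures are $-c/n_1,\dots,-c/n_k$ for some $c>0$.
\end{thm}

The inequality \eqref{eq:gromov} is a standard integration by parts; the new statement is the case of equality.

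\subsection{History and motivation.}
Potentials with bounded gradient are a basic tool in $L^2$-cohomology since the work of Donnelly and Fefferman \cite{DF} and of Gromov \cite{Gromov}. It was in this context that Kai and Ohsawa found their potentials on homogeneous domains.

The converse problem asks whether a potential of constant gradient length forces symmetry. It has been studied for K\"ahler-Einstein metrics. Lee \cite{Lee} and Choi and Lee \cite{CL} obtained such potentials as limits of translates of a given potential, and used them to construct complete holomorphic vector fields. Lee and Seo \cite{LS} described these potentials on the ball.

The result closest to ours is due to Choi, Lee and Seo \cite{CLS}. If $\mathrm{Ric}=-Kg$ with $K>0$, a potential of constant gradient length satisfies $|\grad\,\varphi|^2\ge 2(n+1)/K$. They proved that the universal cover of a closed manifold is the ball if this smallest value is attained. For the smallest value, the Hessian of $\varphi$ is determined pointwise by its gradient, see Remark \ref{rem:CLS}. This is no longer so for the larger values, which include all domains of higher rank. To our knowledge the problem was open for these values. Corollary \ref{cor:KE} settles it, and Theorem \ref{thm:main} shows that the Einstein equation is not needed.

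The level sets of our potentials are parallel hypersurfaces of one and the same constant mean curvature. A closed manifold of negative curvature whose horospheres all have the same constant mean curvature is locally symmetric by \cite{FL,BFL,BCG}. Ledrappier and Wang \cite{LW} used Busemann functions with constant Laplacian to characterize real and complex hyperbolic manifolds under lower curvature bounds. In Theorem \ref{thm:main} only one function is given, the curvature is unrestricted, and spaces of every rank occur.

\section{The main equation and the scheme of the proof of Theorem \ref{thm:main}}
\subsection{The main equation.}
Let $\nabla$ be the Levi-Civita connection. For a function $\varphi$ on $\tM$, put $v=\grad\,\varphi$ and let $A=\nabla v$ be the Hessian, viewed as a self-adjoint $(1,1)$-tensor. Then
$$2i\partial\bar\partial\varphi=\mathcal{L}_v\omega=g((JA+AJ)\cdot,\cdot).$$
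Thus $\varphi$ is a potential if and only if $B:=A-\Id$ anticommutes with $J$. In this case $\trace\,B=0$, so $\mathrm{div}\,v=2n$ and $v$ is not identically zero. Multiplying $g$ and $\varphi$ by the same positive constant does not change $v$. If $|v|$ is constant, we can therefore arrange that
\begin{equation}
\label{eq:main}
|v|=1,\qquad \nabla v=\Id+B,\qquad B\text{ is self-adjoint},\qquad BJ=-JB.
\end{equation}
Conversely, since $\tM$ is simply connected, each solution $v$ of \eqref{eq:main} is the gradient of a potential.

\begin{defn}
$\Sol(g)$ is the set of smooth vector fields on $\tM$ satisfying \eqref{eq:main}, with the topology of $C^\infty$-convergence on compact sets.
\end{defn}

The group $\Gamma$ acts on $\Sol(g)$. Every $v\in\Sol(g)$ is complete, and we denote its flow by $\psi_t$. Since $\mathcal{L}_v\omega=2\omega$, we have
\begin{equation}
\label{eq:scale}
\psi_t^*\omega=e^{2t}\omega,\qquad \psi_t^*\mathrm{vol}=e^{2nt}\,\mathrm{vol}.
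\end{equation}

\begin{lem}
\label{lem:compact}
The space $\Sol(g)$ is compact. For each $k$ there is a constant $C_k$ such that $|\nabla^kv|\le C_k$ on $\tM$ for all $v\in\Sol(g)$.
\end{lem}
\begin{proof}
Normalize the potentials to vanish at a fixed point. They are $1$-Lipschitz and satisfy $\Delta\varphi=2n$. By interior elliptic estimates, each of their derivatives is bounded on each compact set, uniformly in $\varphi$. As \eqref{eq:main} passes to limits, $\Sol(g)$ is compact. The bounds hold on all of $\tM$ because $\Gamma$ preserves $\Sol(g)$ and acts cocompactly.
\end{proof}

\subsection{Scheme of the proof of Theorem \ref{thm:main}.}
One implication is contained in Example \ref{ex:KO}. For the other we adopt the following

\begin{con}
In Sections \ref{sec:basic}--\ref{sec:final}, the metric is scaled so that $\Sol(g)$ is not empty. A dot denotes the covariant derivative $\nabla_v$.
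\end{con}

In Section \ref{sec:basic} we show that the values of $v$ satisfy an algebraic equation involving the curvature tensor, and we compute the linearization of this equation. We also show that the eigenvalues of $A$ lie in $[0,2]$.

The main step is Section \ref{sec:const}. The flow of $v$ expands volume at a constant rate. This yields invariant measures of the geodesic flow for which Ruelle's inequality is an equality. By a theorem of Ledrappier and Young, the algebraic equation may then be differentiated along stable manifolds. The outcome is an ordinary differential equation for $B$ along the flow lines, together with a constraint which leaves only its stationary solutions. Passing to a limit of translates of $v$, we get a solution of \eqref{eq:main} for which $\dot A=0$ and all eigenvalues of $A$ belong to $\{0,1,2\}$.

The flow of this solution rescales the eigenspaces of $A$ by $1$, $e^t$ and $e^{2t}$. In Section \ref{sec:killing} we use that the tensors built from $v$ and $g$ remain bounded for $t\to\pm\infty$. This forces a certain connection to be flat, and its parallel sections are holomorphic Killing vector fields. In Section \ref{sec:final} we conclude with the splitting theorem of Nadel and Frankel. Theorem \ref{thm:spec} is deduced in Section \ref{sec:spec}.

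\subsection{Relation with $h$-projective geometry.}
The plan resembles that of the proof of the Yano-Obata conjecture by Matveev and Rosemann \cite{MR}. They show that a self-adjoint tensor obeys a Riccati equation with constant coefficients along a complete vector field. This leaves at most three eigenvalues and makes the metric explicit along the flow. Rigidity then follows because the curvature of a closed manifold has to stay bounded at both ends of each flow line. We use boundedness along the flow in the same spirit in Section \ref{sec:killing}; our Riccati equation is \eqref{eq:ricA} below.

In \cite{MR} the Riccati equation holds because the flow acts on a two-dimensional space of solutions of a linear equation. For holomorphic gradient fields, the evolution of the Hessian can likewise be found by a local computation, as in \cite{DP} and in the recent rigidity theorem for K\"ahler-Ricci solitons of constant scalar curvature \cite{HLOWZ}. Our vector field is not holomorphic, and we derive the equation from entropy instead.

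Several other tools are borrowed. Limits of translated potentials appear in \cite{Lee,CL}, and measures on a suspended space of Busemann functions appear in \cite{LW}. Averaging the images of a volume goes back to Pesin and Sinai \cite{PS}. The vanishing of invariant tensors of the wrong weight is familiar from the rigidity theory of Anosov flows \cite{Kanai,BFL}.

\section{Basic properties of solutions of equation \eqref{eq:main}}
\label{sec:basic}
\subsection{The curvature tensor along $v$.}
We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and write $R_vX=R(X,v)v$. The identity $R(JX,JY)=R(X,Y)$ and the first Bianchi identity give
\begin{equation}
\label{eq:kaehler}
R(Jv,X)v=R_vJX,\qquad R(Jv,v)X=JR_vX+R_vJX.
\end{equation}

\begin{lem}
\label{lem:first}
Every $v\in\Sol(g)$ satisfies $Av=0$, $AJv=2Jv$ and
\begin{gather}
R_v=-(\Id+B^2)-(\dot B+2B),\label{eq:Rv}\\
R_vJv=-4Jv,\qquad R(v,Jv)=2J(\Id+B^2),\label{eq:RvJv}\\
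\nabla_{Jv}B=J(\dot B+4B).\label{eq:CR}
\end{gather}
\end{lem}
\begin{proof}
Since $|v|=1$ and $A$ is self-adjoint, $Av=0$. In particular the flow lines of $v$ are geodesics. Further, $Bv=-v$, so $BJv=Jv$ and $AJv=2Jv$. Note that $(2\Id-A)J=JA$. Differentiating $Av=0$ and $AJv=2Jv$ we find
$$(\nabla_XA)v=-A^2X,\qquad (\nabla_XA)Jv=(2\Id-A)JAX=JA^2X.$$
We substitute these into $R(X,Y)v=(\nabla_XA)Y-(\nabla_YA)X$.

For $Y=v$ we get $R_v=-A^2-\dot B$, which is \eqref{eq:Rv}. The first bracket in \eqref{eq:Rv} commutes with $J$ and the second anticommutes with $J$. Together with $\dot BJv=0$ and \eqref{eq:kaehler}, this gives \eqref{eq:RvJv}.

For $Y=Jv$ we get, using \eqref{eq:kaehler},
$$\nabla_{Jv}B=JA^2+R_vJ=J\big((\Id+B)^2-(\Id+B^2)+(\dot B+2B)\big),$$
which is \eqref{eq:CR}.
\end{proof}

Let $SM$ be the unit tangent bundle. For $w\in S_xM$, the connection identifies $T_wSM$ with the set of pairs $(X,Y)$ of vectors of $T_xM$ with $Y\perp w$; here $X$ is the horizontal and $Y$ the vertical part. We identify tangent spaces of $\tM$ and $M$ by the covering map. The formula
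$$\Theta(w)=R(Jw,w)w+4Jw$$
defines a smooth section of the pullback of $TM$ to $SM$. At each of its zeros it has a well-defined differential $d\Theta_w:T_wSM\to T_xM$.

\begin{lem}
\label{lem:theta}
Let $v\in\Sol(g)$ and $w=v(x)$. Then $\Theta(w)=0$, and for all $X$ and all $Y\perp w$,
\begin{equation}
\label{eq:dtheta}
d\Theta_w(X,AX)=0,\qquad d\Theta_w(0,Y)=2J(\dot B+2B-2B^2)Y.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:RvJv}, $\Theta\circ v$ vanishes identically. The differential of the map $v:\tM\to S\tM$ is $X\mapsto(X,AX)$, which gives the first formula. By \eqref{eq:kaehler} and \eqref{eq:Rv},
\begin{align*}
d\Theta_w(0,Y)&=R(JY,v)v+R(Jv,Y)v+R(Jv,v)Y+4JY\\
&=3R_vJY+JR_vY+4JY=J\big(-4(\Id+B^2)+2(\dot B+2B)+4\Id\big)Y.\qedhere
\end{align*}
\end{proof}

\begin{rem}
\label{rem:CLS}
The trace of \eqref{eq:Rv} reads $\mathrm{Ric}(v,v)=-2n-\trace\,B^2\le-2(n+1)$. The case treated in \cite{CLS} is that of equality, in which $B$ vanishes on the orthogonal complement of $v$ and $Jv$.
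\end{rem}

\subsection{A global bound for the eigenvalues of $A$.}
The planes spanned by $v$ and $Jv$ form the Monge-Amp\`ere foliation of $-e^{-2\varphi}$, and $B$ is essentially its twist tensor. The next lemma is a version of the Ahlfors-type estimate for this tensor which goes back to Bedford and Burns \cite{BB,Burns}. We give a direct proof.

\begin{lem}
\label{lem:convex}
For every $v\in\Sol(g)$, the eigenvalues of $A$ lie in $[0,2]$. In particular, $t\mapsto|d\psi_t(X)|$ is nondecreasing for every tangent vector $X$.
\end{lem}
\begin{proof}
For a $(1,1)$-tensor $T$ anticommuting with $J$, put $T'=\nabla_{Jv}T-4JT$. Then \eqref{eq:CR} says that $B'=J\dot B$. Since $[v,Jv]=-2Jv$, the Ricci identity and \eqref{eq:RvJv} give
$$\nabla_v\nabla_{Jv}B-\nabla_{Jv}\dot B+2\nabla_{Jv}B=[R(v,Jv),B]=4J(B+B^3).$$
Inserting \eqref{eq:CR}, we obtain $(\dot B)'=J(\ddot B+2\dot B+4B-4B^3)$. As $B''=J(\dot B)'$, it follows that
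\begin{equation}
\label{eq:second}
\ddot B+B''+2\dot B=4(B^3-B).
\end{equation}

Let $\beta$ be the supremum of $g(BX,X)$ over all $v\in\Sol(g)$ and all unit vectors $X\in T\tM$. By Lemma \ref{lem:compact} and cocompactness it is attained, for some $v$ and some $X\in T_x\tM$, and then $BX=\beta X$. Extend $X$ along the flow line of $v$ through $x$ by $\nabla_vX=0$, and along the flow line of $Jv$ by $\nabla_{Jv}X=2JX$. Both extensions have length one. If $T$ anticommutes with $J$, the derivative of $g(TX,X)$ is $g(\dot TX,X)$ along the first curve and $g(T'X,X)$ along the second.

On both curves $g(BX,X)$ is maximal at $x$. Hence, at $x$,
$$g(\dot BX,X)=0,\qquad g(\ddot BX,X)\le0,\qquad g(B''X,X)\le0.$$
Now \eqref{eq:second} gives $\beta^3-\beta\le 0$, so $\beta\le1$. The spectrum of $B$ is symmetric about $0$ because $BJ=-JB$. Thus it lies in $[-1,1]$. The last assertion follows from $\mathcal{L}_vg=2g(A\cdot,\cdot)\ge0$.
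\end{proof}

\section{Existence of a solution whose eigenvalues are constant}
\label{sec:const}
This section is devoted to the following statement.

\begin{thm}
\label{thm:const}
If $\Sol(g)$ is not empty, it contains a vector field for which $B^3=B$ and $\dot B=0$ on all of $\tM$.
\end{thm}

We shall use two results from smooth ergodic theory. Neither requires ergodicity, and both allow zero exponents.

\begin{thm}[{Ruelle \cite{Ruelle}; Ledrappier and Young \cite[Theorem A]{LY}}]
\label{thm:LY}
Let $f$ be a $C^2$-diffeomorphism of a closed manifold and $\mu$ an invariant Borel probability measure. Let $\chi^+$ be the sum of the positive Lyapunov exponents, counted with multiplicity. Then the entropy satisfies $h_\mu(f)\le\int\chi^+d\mu$. If equality holds, the conditional measures of $\mu$ on the unstable manifolds are absolutely continuous.
\end{thm}

\subsection{Invariant measures and their entropy.}
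\label{sec:measures}
By Lemma \ref{lem:compact}, the space
$$Z=(\tM\times\Sol(g))/\Gamma$$
is compact and metrizable. It carries the homeomorphism $\Psi[x,v]=[\psi_1(x),v]$, where $\psi_t$ is the flow of $v$. Let $G_t$ be the geodesic flow on $SM$ or $S\tM$. The continuous map $p:Z\to SM$, $p[x,v]=v(x)$, satisfies $p\circ\Psi=G_1\circ p$.

We use the Sasaki distance $d$ on $S\tM$ and on $SM$. Choose $\delta>0$ with $d(w,\gamma w)>2\delta$ for all $w\in S\tM$ and all $\gamma\in\Gamma\setminus\{1\}$. Then choose $\varepsilon\in(0,\delta)$ such that $d(w,w')<\varepsilon$ implies $d(G_1w,G_1w')<\delta$ in $S\tM$.

Fix $v_0\in\Sol(g)$ and a ball $O\subset\tM$ so small that $v_0(O)\subset S\tM$ has diameter less than $\varepsilon$. Let $m$ be the image of the normalized volume of $O$ under $x\mapsto[x,v_0]$. Let $\hat\mu$ be any weak limit point of the probability measures
\begin{equation}
\label{eq:averages}
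m_N=\frac1N\sum_{k=0}^{N-1}\Psi^k_*m.
\end{equation}
Then $\hat\mu$ is $\Psi$-invariant and $\mu:=p_*\hat\mu$ is $G_1$-invariant.

\begin{lem}
\label{lem:entropy}
We have $h_\mu(G_1)\ge 2n$.
\end{lem}
\begin{proof}
Take a finite Borel partition $\mathcal{Q}$ of $SM$ into sets of diameter less than $\varepsilon$ with $\mu$-null boundaries, and put $\mathcal{Q}^N=\bigvee_{k=0}^{N-1}G_{-k}\mathcal{Q}$. Let $x,y\in O$ be points for which $v_0(x)$ and $v_0(y)$ project to the same element of $\mathcal{Q}^N$. We claim that, in $S\tM$,
$$d(G_kv_0(x),G_kv_0(y))<\varepsilon\qquad\text{for }0\le k\le N-1.$$
This holds for $k=0$. If it holds for $k-1$, the two vectors at time $k$ are $\delta$-close. Their projections are $\varepsilon$-close, so one vector is $\varepsilon$-close to a $\gamma$-translate of the other. The choice of $\delta$ forces $\gamma=1$, and the claim follows.

Thus the part of $O$ corresponding to one element of $\mathcal{Q}^N$ is mapped by $\psi_{N-1}$ into a ball of radius $\varepsilon$. By \eqref{eq:scale}, every element of $\mathcal{Q}^N$ has $p_*m$-measure at most $Ce^{-2nN}$, with $C$ independent of $N$. Therefore the entropy of this partition satisfies $H_{p_*m}(\mathcal{Q}^N)\ge 2nN-\log C$.

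Subadditivity and concavity of $H$ give, for $1<q<N$, Misiurewicz's inequality
$$\frac qN\,H_{p_*m}(\mathcal{Q}^N)\le H_{p_*m_N}(\mathcal{Q}^q)+\frac{2q^2}{N}\log\#\mathcal{Q},$$
see the proof of \cite[Theorem 8.6]{Walters}. The elements of $\mathcal{Q}^q$ have $\mu$-null boundaries. Letting $N\to\infty$ along the subsequence defining $\hat\mu$, we get $H_\mu(\mathcal{Q}^q)\ge 2nq$ for all $q>1$.
\end{proof}

\subsection{The differential equation for $B$ holds almost everywhere.}
The subspaces
$$\mathcal{C}_w=\{(X,Y):X,Y\perp w\}\subset T_wSM$$
are complementary to the direction of the geodesic flow. The flow preserves them, together with the symplectic form
$$\sigma((X,Y),(X',Y'))=g(X,Y')-g(Y,X').$$
We denote $\sigma$-orthogonal complements in $\mathcal{C}_w$ by the superscript $\sigma$. For $\mu$-almost every $w$, the Oseledets theorem gives a splitting $\mathcal{C}_w=\mathcal{E}^s\oplus\mathcal{E}^0\oplus\mathcal{E}^u$ according to negative, zero and positive exponents. Two Oseledets subspaces are $\sigma$-orthogonal unless their exponents add up to zero. Hence the exponents are symmetric about $0$, and
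\begin{equation}
\label{eq:perp}
(\mathcal{E}^u)^\sigma=\mathcal{E}^0\oplus\mathcal{E}^u,\qquad(\mathcal{E}^s)^\sigma=\mathcal{E}^s\oplus\mathcal{E}^0.
\end{equation}

To a point $[x,v]\in Z$ with $w=v(x)$ we attach the subspace
$$L=\{(X,AX):X\perp w\}\subset\mathcal{C}_w.$$
It is Lagrangian, because $A$ is self-adjoint. The flow $\psi_t$ preserves $v$ and $v^\perp$, and $G_t\circ v=v\circ\psi_t$. Therefore the family $L$ is invariant:
\begin{equation}
\label{eq:Linv}
dG_t(X,AX)=(d\psi_tX,\,A\,d\psi_tX).
\end{equation}

\begin{lem}
\label{lem:lyap}
At $\hat\mu$-almost every point $[x,v]$ the following statements hold:
\begin{enumerate}
\item The sum of the positive Lyapunov exponents of $G_1$ at $v(x)$ equals $2n$.
\item For every $Y\in T_x\tM$, the vector $(0,AY)$ lies in $L+\mathcal{E}^s$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:Linv} and Lemma \ref{lem:convex}, the vectors of $L$ stay bounded for $t\to-\infty$. Hence $L\subset\mathcal{E}^0\oplus\mathcal{E}^u$. Taking complements and using \eqref{eq:perp}, we find $\mathcal{E}^u\subset L$. Thus
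$$L=\mathcal{E}^u\oplus L_0,\qquad L_0:=L\cap\mathcal{E}^0.$$
By the Oseledets theorem, the exponential growth rate of the volume on $L$ is therefore the sum of the positive exponents. On the other hand, $d\psi_t$ multiplies the volume on $v^\perp$ by $e^{2nt}$, and the map $X\mapsto(X,AX)$ is uniformly bi-Lipschitz. So the rate is $2n$.

(2) Let $N_0=\{X:(X,AX)\in L_0\}$. This is a measurable family of subspaces over $Z$, invariant under $d\psi_1$. Let $j$ be the logarithm of the Jacobian of $d\psi_1|_{N_0}$, with $j=0$ where $N_0=0$. By Lemma \ref{lem:convex}, $j$ is bounded and nonnegative. Its Birkhoff averages tend to zero almost everywhere, since $L_0\subset\mathcal{E}^0$. Hence $\int j\,d\hat\mu=0$, and $j=0$ almost everywhere.

At such a point $d\psi_1|_{N_0}$ preserves volume and shortens no vector, so it is an isometry. For $X\in N_0$, the nondecreasing function $|d\psi_tX|^2$ is then constant on $[0,1]$. Its derivative at $0$ is $2g(AX,X)$. Since $A\ge0$, we conclude that $AX=0$. Consequently
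$$\sigma((X,AX),(0,AY))=g(AX,Y)=0\qquad\text{for all }X\in N_0.$$
So $(0,AY)\in L_0^\sigma$. By \eqref{eq:perp}, $(L+\mathcal{E}^s)^\sigma=L\cap(\mathcal{E}^s\oplus\mathcal{E}^0)=L_0$, that is, $L_0^\sigma=L+\mathcal{E}^s$.
\end{proof}

\begin{lem}
\label{lem:ode}
At $\hat\mu$-almost every point of $Z$ we have $B^3=B$ and $\dot B=0$.
\end{lem}
\begin{proof}
We apply Theorem \ref{thm:LY} to $f=G_{-1}$. By Lemma \ref{lem:lyap}(1) and the symmetry of the exponents, $\chi^+=2n$ almost everywhere. By Lemma \ref{lem:entropy}, $h_\mu(G_{-1})=h_\mu(G_1)\ge2n$. So equality holds, and $\mu$ has absolutely continuous conditional measures on the stable manifolds of $G_1$. These are immersed $C^1$-submanifolds tangent to $\mathcal{E}^s$.

Consider the set of Oseledets regular vectors $w$ for which $\Theta(w)=0$ and $d\Theta_w|_{\mathcal{E}^s}\neq0$. By the implicit function theorem, its intersection with any stable manifold is covered by countably many hypersurfaces of that manifold. Hence this set is $\mu$-null. Since $\Theta$ vanishes on $p(Z)$, which has full measure, $d\Theta_w$ vanishes on $\mathcal{E}^s$ for $\mu$-almost every $w$.

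By Lemma \ref{lem:theta}, $d\Theta_w$ also vanishes on $L$. By Lemma \ref{lem:lyap}(2), it vanishes on all vectors $(0,AY)$. In view of \eqref{eq:dtheta}, this means that
$$0=(\dot B+2B-2B^2)(\Id+B)=(\dot B+2B-2B^3)+\dot BB.$$
The bracket on the right anticommutes with $J$, whereas $\dot BB$ commutes with $J$. Therefore
\begin{equation}
\label{eq:ode}
\dot B=2B^3-2B\qquad\text{and}\qquad\dot BB=0.
\end{equation}
The first equation implies the Riccati equation
\begin{equation}
\label{eq:ricA}
\nabla_v(B^2)=4(B^2)^2-4B^2
\end{equation}
for the Hermitian tensor $B^2$. The second equation and its adjoint show that the left-hand side of \eqref{eq:ricA} is zero. Thus $B^4=B^2$. Since $B$ is self-adjoint, $B^3=B$, and then $\dot B=0$ by \eqref{eq:ode}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:const}.}
The function $F=|B^3-B|^2+|\dot B|^2$ is continuous on $Z$. By Lemma \ref{lem:ode}, its integral vanishes for every limit point of the sequence \eqref{eq:averages}. Let $F_0(x)=F[x,v_0]$, and let $\psi_t$ be the flow of $v_0$. Then
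\begin{equation}
\label{eq:cesaro}
\lim_{N\to\infty}\frac1N\sum_{k=0}^{N-1}\int_OF_0\circ\psi_k=0.
\end{equation}
This holds for all sufficiently small balls $O$. As $F_0\ge0$, it holds for all bounded open sets.

Let $U_r(z)$ denote the ball of radius $r$ about $z\in\tM$, and let $b_r$ be the largest volume of such a ball. Fix $r>0$ and a ball $O$, and let $O_r$ be the $r$-neighborhood of $O$. For $k\ge0$ the map $\psi_{-k}$ is $1$-Lipschitz by Lemma \ref{lem:convex}. Hence $U_r(z)\subset\psi_k(O_r)$ for all $z\in\psi_k(O)$. By \eqref{eq:scale} and Fubini's theorem,
\begin{align*}
\int_O\Big(\int_{U_r(\psi_k(x))}F_0\Big)dx&=e^{-2nk}\int_{\psi_k(O)}\Big(\int_{U_r(z)}F_0\Big)dz\\
&\le b_r\,e^{-2nk}\int_{\psi_k(O_r)}F_0=b_r\int_{O_r}F_0\circ\psi_k.
\end{align*}
By \eqref{eq:cesaro} for $O_r$, the right-hand side is arbitrarily small for suitable $k$. So for every $r\in\mathbb{N}$ there is a point $z_r$ with $\int_{U_r(z_r)}F_0<1/r$.

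Choose $\gamma_r\in\Gamma$ moving $z_r$ into a fixed compact set. By Lemma \ref{lem:compact}, a subsequence of $(\gamma_r)_*v_0$ converges to some $v\in\Sol(g)$. The integral of $F[\,\cdot\,,v]$ over any ball is zero, so this function vanishes identically. This proves Theorem \ref{thm:const}. \qed

\section{Construction of holomorphic Killing vector fields}
\label{sec:killing}
\begin{con}
In this section and the next, $v$ is a solution as in Theorem \ref{thm:const}.
\end{con}

Our aim here is

\begin{prop}
\label{prop:killing}
For every $x\in\tM$ there is a holomorphic Killing vector field $\xi$ on $\tM$ with $\xi(x)=Jv(x)$.
\end{prop}

\subsection{Bounded tensors along the flow of $v$.}
Since $B^3=B$, there is an orthogonal splitting
$$T\tM=E_0\oplus E_1\oplus E_2,\qquad E_a=\ker(A-a\,\Id),$$
with $JE_0=E_2$ and $Jv\in E_2$. The projections $P_a$ onto $E_a$ are polynomials in $A$. They are therefore smooth, and all their covariant derivatives are bounded by Lemma \ref{lem:compact}.

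We have $\mathcal{L}_vA=\dot A+[A,\nabla v]=0$, so the flow preserves each $E_a$. Put $g_a=g(P_a\cdot,P_a\cdot)$. From $\mathcal{L}_vg=2g(A\cdot,\cdot)$ we obtain
\begin{equation}
\label{eq:ga}
\psi_t^*g_a=e^{2at}g_a,\qquad \psi_t^*g=g_0+e^{2t}g_1+e^{4t}g_2.
\end{equation}

\begin{lem}
\label{lem:weight}
Let $T$ be a bounded tensor field with arguments in $E_{a_1},\dots,E_{a_k}$. Suppose that either $T$ is real-valued and $\psi_t^*T=e^{ct}T$, or $T$ takes values in $E_c$ and $\psi_t^*T=T$. If $c\ne a_1+\dots+a_k$, then $T=0$.
\end{lem}
\begin{proof}
In both cases, \eqref{eq:ga} gives for $X_i\in E_{a_i}$
$$e^{ct}\,|T(X_1,\dots,X_k)|=|T(d\psi_tX_1,\dots,d\psi_tX_k)|\le Ce^{(a_1+\dots+a_k)t}|X_1|\cdots|X_k|.$$
Now let $t\to+\infty$ or $t\to-\infty$.
\end{proof}

\begin{cor}
\label{cor:integrable}
The distributions $E_0$, $E_2$ and $E_0\oplus E_2$ are integrable.
\end{cor}
\begin{proof}
Let $X$ and $Y$ be sections of $E_a$ and $E_b$, and let $c\notin\{a,b\}$. Then
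$$P_c[X,Y]=P_c(\nabla_XP_b)Y-P_c(\nabla_YP_a)X$$
is a bounded tensor, and it is invariant under the flow. By Lemma \ref{lem:weight} it vanishes unless $c=a+b$. For $a,b\in\{0,2\}$ this equality is incompatible with $c\in\{0,1,2\}\setminus\{a,b\}$.
\end{proof}

\subsection{A flat connection on $E_2$.}
For sections $\xi$ of $E_2$ we define
$$D_X\xi=P_2[X,\xi]\quad\text{if }X\in E_0\oplus E_1,\qquad D_X\xi=P_2\nabla_X\xi\quad\text{if }X\in E_2.$$
Equivalently, for all $X$,
\begin{equation}
\label{eq:D}
D_X\xi=\nabla_X\xi-(\nabla_XP_2)\xi+(\nabla_\xi P_2)(X-P_2X).
\end{equation}
Thus $D$ is a connection on the bundle $E_2$.

\begin{lem}
\label{lem:flat}
The connection $D$ is invariant under $\psi_t$ and flat.
\end{lem}
\begin{proof}
In the directions of $E_0\oplus E_1$, the definition of $D$ uses only the splitting, which is invariant. In the directions of $E_2$, it is the Levi-Civita connection of the leaves of $E_2$, and $\psi_t$ maps leaves to leaves homothetically. So $D$ is invariant.

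Its curvature $R^D$ is then invariant as well, and it is bounded by \eqref{eq:D}. Let $X\in E_a$ and $Y\in E_b$. By Lemma \ref{lem:weight}, $R^D(X,Y)\xi=0$ unless $a+b+2=2$, that is, unless $a=b=0$. For sections $X,Y$ of $E_0$, Corollary \ref{cor:integrable} gives $D_XD_Y\xi=P_2[X,[Y,\xi]]$ and $D_{[X,Y]}\xi=P_2[[X,Y],\xi]$. Hence $R^D(X,Y)\xi=0$ by the Jacobi identity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:killing}.}
Since $\tM$ is simply connected, each vector of $E_2$ extends uniquely to a $D$-parallel section $\xi$. As $Jv\in E_2$, it suffices to show that $\mathcal{L}_\xi g=0$ and $\mathcal{L}_\xi\omega=0$ for these sections.

By \eqref{eq:D}, the value of $\nabla\xi$ at a point is a linear function of the value of $\xi$ at that point, with uniformly bounded coefficients. Therefore the expressions
\begin{align*}
T_1(\xi,X)&=P_b[\xi,X]&&(X\in E_a,\ b\ne a),\\
T_2(\xi,X,Y)&=(\mathcal{L}_\xi g_a)(X,Y)&&(X,Y\in E_a),\\
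T_3(\xi,X,Y)&=(\mathcal{L}_\xi\omega)(X,Y)&&(X\in E_a,\ Y\in E_b)
\end{align*}
define bounded tensors whose first argument lies in $E_2$. The flow maps parallel sections to parallel sections. By \eqref{eq:ga} and \eqref{eq:scale} we thus have
$$\psi_t^*T_1=T_1,\qquad\psi_t^*T_2=e^{2at}T_2,\qquad\psi_t^*T_3=e^{2t}T_3.$$
We apply Lemma \ref{lem:weight} three times.

The tensor $T_1$ vanishes unless $b=a+2$, that is, unless $a=0$ and $b=2$. In that case $T_1(\xi,X)=-D_X\xi=0$. Hence $\xi$ preserves each $E_a$.

The tensor $T_2$ vanishes, since $2a\ne2+2a$. As $\xi$ preserves the splitting, $\mathcal{L}_\xi g_a=0$ for all $a$, and so $\mathcal{L}_\xi g=0$.

The tensor $T_3$ vanishes unless $a=b=0$. But $\omega$ restricts to zero on $E_0$, because $JE_0=E_2\perp E_0$, and $\xi$ preserves $E_0$. So $T_3$ vanishes in this case too, and $\mathcal{L}_\xi\omega=0$. \qed

\section{Final step in the proof of Theorem \ref{thm:main}}
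\label{sec:final}
On $\tM$ we have $\omega=\frac12d(\iota_v\omega)$, so $M$ is K\"ahler hyperbolic. Such a manifold has ample canonical bundle; this is \cite[Theorem 2.11]{CY}, which builds on \cite{Gromov}. We may therefore use the following result.

\begin{thm}[Nadel \cite{Nadel}, Frankel \cite{Frankel}]
\label{thm:frankel}
A closed complex manifold with ample canonical bundle has a finite unramified cover biholomorphic to a product $M_1\times M_2$, where $\tM_1$ is a bounded symmetric domain and the group $\Aut(\tM_2)$ of biholomorphisms is discrete. Either factor may be a point.
\end{thm}

Write $\tM=\Omega\times\tM_2$ with $\Omega=\tM_1$. We do not yet know that $g$ is a product metric. However, $\Aut(\tM)$ preserves the product of the complete K\"ahler-Einstein metrics of the two factors \cite{Yau}. That metric has no flat de Rham factor, so the identity component $\Aut_0(\tM)$ acts factor by factor. Hence $\Aut_0(\tM)=\Aut_0(\Omega)$.

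Let $\mathfrak{g}$ be the Lie algebra of holomorphic Killing vector fields of $(\tM,g)$. These fields are complete, so $\mathfrak{g}$ is contained in the Lie algebra of $\Aut_0(\Omega)$. It is normalized by $\pi_1(M_1)\subset\Gamma$, which is a cocompact lattice in $\Aut(\Omega)$. The group $\Aut_0(\Omega)$ is semisimple without compact factors. By the Borel density theorem \cite{Borel}, $\mathfrak{g}$ is an ideal. Thus $\Omega=\Omega'\times\Omega''$, where $\Aut_0(\Omega')$ has Lie algebra $\mathfrak{g}$. We get
$$\tM=\Omega'\times W,\qquad W=\Omega''\times\tM_2,$$
and $\Aut_0(\Omega')$, acting on the first factor, preserves $g$.

For each $y\in\Omega'$ this group contains the symmetry $s_y$ of $\Omega'$ at $y$. At the points of $\{y\}\times W$, the isometry $s_y\times\mathrm{id}$ acts by $-1$ on $T\Omega'$ and by $+1$ on $TW$. Hence $T\Omega'$ and $TW$ are $g$-orthogonal everywhere.

By Proposition \ref{prop:killing}, $Jv$ is everywhere tangent to the complex distribution $T\Omega'$, and so is $v$. The potential $\varphi$ with $\grad\,\varphi=v$ is therefore constant on each complex submanifold $\{y\}\times W$. Then $\omega=i\partial\bar\partial\varphi$ restricts to zero on this submanifold, so $W$ is a point. Consequently $\tM=\Omega'$ is a bounded symmetric domain, and $g$ is invariant under $\Aut_0(\Omega')$. This proves Theorem \ref{thm:main}. \qed

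\section{Proof of Theorem \ref{thm:spec}}
\label{sec:spec}
Multiplying $g$ and $\eta$ by the same constant, we may assume $\|\eta\|_\infty=\frac12$. Define the vector field $V$ by $\iota_V\omega=2\eta$. Then $|V|\le1$ and $d(\iota_V\omega)=2\omega$, which implies $\mathrm{div}\,V=2n$ in the sense of distributions. For $u\in C_c^\infty(\tM)$, integration by parts gives
\begin{equation}
\label{eq:defect}
\int|du|^2-n^2\int u^2=\int q(u,V),\qquad q(u,V):=|\grad\,u+nuV|^2+n^2(1-|V|^2)u^2.
\end{equation}
Since $q\ge0$, we get $\lambda_0(\tM)\ge n^2$, which is \eqref{eq:gromov}.

\begin{lem}
\label{lem:equality}
If $\lambda_0(\tM)=n^2$, then $\Sol(g)$ is not empty.
\end{lem}
\begin{proof}
By \eqref{eq:defect}, the ratio $\int q(u,V)/\int u^2$ can be made arbitrarily small. Averaging over the centers of the balls with Fubini's theorem, we find for every $k\in\mathbb{N}$ a function $u_k$ and a point $z_k$ such that
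$$\int_{U_k(z_k)}q(u_k,V)<\frac1k,\qquad\int_{U_1(z_k)}u_k^2=1.$$
We move $z_k$ into a fixed compact set by an element of $\Gamma$. We keep the names $u_k,z_k$ and call the translated vector field $V_k$. After passing to a subsequence, $z_k\to z$ and $V_k$ converges weakly-$*$ in $L^\infty$ to a field $v$ with $|v|\le1$ and $d(\iota_v\omega)=2\omega$. Moreover, $q(u_k,V_k)\to0$ in $L^1_{\mathrm{loc}}$.

We use the following observation. Let $u\in H^1_{\mathrm{loc}}$ satisfy $|du|\le n|u|$ on a connected open set. The gradient of $\log(u^2+\tau)$ is bounded by $2n$ for all $\tau>0$. Letting $\tau\to0$, we see that either $u\equiv0$ or $\log|u|$ is locally Lipschitz.

The $u_k$ are bounded in $L^2$ on every bounded, connected smooth domain containing $U_2(z)$. Otherwise we divide them by their norms on this domain and apply Rellich's theorem. The limit is nonzero, satisfies $\grad\,u=-nuv$ and vanishes near $z$, which contradicts the observation.

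Hence a subsequence of $u_k$ converges, strongly in $L^2_{\mathrm{loc}}$ and weakly in $H^1_{\mathrm{loc}}$, to a nonzero function $u$ with $\grad\,u=-nuv$. By the observation, $\varphi=-\frac1n\log|u|$ is Lipschitz, with $\grad\,\varphi=v$. It is smooth because $\Delta\varphi=2n$, and it is a potential because $\mathcal{L}_v\omega=2\omega$.

It remains to show that $|v|=1$. For $\chi\in C_c^\infty(\tM)$ we have
$$n\int\chi u_k^2|V_k|^2=-\int\chi u_k\,du_k(V_k)+o(1)=\frac12\int u_k^2\big(2n\chi+d\chi(V_k)\big)+o(1).$$
The left-hand side tends to $n\int\chi u^2$, since $(1-|V_k|^2)u_k^2\to0$ in $L^1_{\mathrm{loc}}$. The right-hand side tends to $\frac12\int u^2(2n\chi+d\chi(v))=n\int\chi u^2|v|^2$. As $u$ has no zeros, $|v|=1$.
\end{proof}

Suppose now that $\lambda_0(\tM)=n^2$. By Lemma \ref{lem:equality} and Theorem \ref{thm:main}, $\tM$ is a Hermitian symmetric space of noncompact type. Take $v$ as in Theorem \ref{thm:const}, so that $R_v=-A^2$ by \eqref{eq:Rv}. Fix a point, and choose a maximal flat and a closed positive Weyl chamber in it which contains the value of $v$ at this point.

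We use the following standard facts \cite{Helgason,Moore}. The nonzero eigenvalues of $R_v$ are the nonzero numbers $-\alpha(v)^2$, where $\alpha$ runs over the positive restricted roots, with multiplicities $m_\alpha$. The element $\rho=\frac12\sum m_\alpha\alpha$ is regular, and $\lambda_0(\tM)=|\rho|^2$. The root system of an irreducible factor of rank $r$ is of type $C_r$ or $BC_r$.

It follows that $\alpha(v)\in\{0,1,2\}$ for all positive roots, and that $2\rho(v)=\trace\,A=2n$. Since $|\rho|=n$ and $|v|=1$, the vector $v$ is dual to $\rho/n$. In particular it is regular. In a factor of rank $r\ge2$, the roots $2e_1$, $e_1+e_2$ and $2e_2$ would take three different positive values on $v$, which is impossible. Hence $\tM=\prod\mathbb{C}H^{n_i}$.

Let $-4\kappa_i^2$ be the holomorphic sectional curvature of the $i$-th factor. The corresponding component of $\rho$ has length $n_i\kappa_i$, so the component $v_i$ of $v$ has length $n_i\kappa_i/n$. The equation $R_vJv=-4Jv$ gives $\kappa_i|v_i|=1$. Thus $\kappa_i^2=n/n_i$, and the curvatures have the form stated in Theorem \ref{thm:spec}.

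Conversely, let $\tM$ be such a product, scaled so that $\kappa_i^2=n/n_i$. Let $v$ be the gradient of the sum of the potentials of Example \ref{ex:ball}. Then $|v|^2=\sum\kappa_i^{-2}=1$, and $\lambda_0(\tM)=\sum n_i^2\kappa_i^2=n^2$. So equality holds in \eqref{eq:gromov} for $\eta=\frac12\iota_v\omega$. This proves Theorem \ref{thm:spec}. \qed

\end{document}
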